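\documentclass[11pt,a4paper]{amsart}
\usepackage[centering, margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[hidelinks]{hyperref}

\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Hb}{\mathbb{H}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\ol}{\overline}
\newcommand{\adeg}{\widehat{\deg}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
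\DeclareMathOperator{\SL}{SL}
\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}

\begin{document}

\title[The Weyl Bound for Newforms of Equal Level]{The Weyl Bound for Rankin--Selberg and Triple Product $L$-Functions of Newforms of Equal Level}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the Weyl bound in the level aspect for the Rankin--Selberg $L$-function of two weight two newforms of the same level whose characters are primitive and have primitive product. We also prove it for their triple product with any holomorphic or Maa\ss{} newform of this level and complementary character.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Results}

A benchmark in the subconvexity problem is the Weyl bound, which replaces the convexity bound $O_{\e}(Q^{1/4 + \e})$ for an $L$-function of conductor $Q$ by $O_{\e}(Q^{1/6 + \e})$. In the level aspect, this is known for Dirichlet $L$-functions and for several families of degree two \cite{CI00,PY20,PY23,Yan26}. For Rankin--Selberg and triple product $L$-functions of newforms of prime level, the known savings are far smaller, and they require that the forms do not all ramify together. Holowinsky and Munshi \cite{HM13} single out the convolution of two forms of the same level as a case of particular interest that their method does not reach.

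In this paper, we prove the Weyl bound for two families in which every form has the same level. Throughout, $q > 1$ is an integer and $\chi_1,\chi_2,\chi_3$ are Dirichlet characters modulo $q$ such that
\begin{equation}
\label{eqn:characters}
\text{$\chi_1$, $\chi_2$, and $\chi_3$ are even and primitive, and $\chi_1 \chi_2 \chi_3$ is principal.}
\end{equation}
When $q$ is prime, $\chi_1$ and $\chi_2$ may be any nonprincipal even characters with $\chi_2 \neq \ol{\chi_1}$. If $f$, $g$, and $h$ are cuspidal newforms of level $q$ with these characters, then $L(s,f \otimes g)$ has degree $4$ and conductor $q^3$, while $L(s,f \otimes g \otimes h)$ has degree $8$ and conductor $q^6$. The convexity bounds are therefore $O_{\e}(q^{3/4 + \e})$ and $O_{\e}(q^{3/2 + \e})$.

For $T \geq 1$, we let $\cB_T(q,\chi_3)$ denote the set of cuspidal newforms $h$ of level $q$ and character $\chi_3$ that are either holomorphic of weight $k_h \leq T$ or Maa\ss{} of weight $0$ with spectral parameter $|t_h| \leq T$. Our main result bounds the first moment of triple product $L$-functions over this family.

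\begin{theorem}
\label{thm:triple}
Assume \eqref{eqn:characters}, and let $f$ and $g$ be holomorphic cuspidal newforms of weight $2$, level $q$, and characters $\chi_1$ and $\chi_2$. For all $T \geq 1$ and $\e > 0$,
\begin{equation}
\label{eqn:triplemoment}
\sum_{h \in \cB_T(q,\chi_3)} L\left(\frac{1}{2},f \otimes g \otimes h\right) \ll_{T,\e} q^{1 + \e}.
\end{equation}
Each summand is nonnegative, and so each satisfies the Weyl bound
\[L\left(\frac{1}{2},f \otimes g \otimes h\right) \ll_{T,\e} q^{1 + \e}.\]
\end{theorem}

Replacing $h$ by an Eisenstein series leads to the following.

\begin{theorem}
\label{thm:RS}
With $f$ and $g$ as in Theorem \ref{thm:triple}, we have for $t \in [-T,T]$ the Weyl bound
\[L\left(\frac{1}{2} + it,f \otimes g\right) \ll_{T,\e} q^{\frac{1}{2} + \e}.\]
\end{theorem}

The implied constants are independent of the forms and of their characters, and no factorisation of $q$ is required. For large fixed $T$, the family in \eqref{eqn:triplemoment} has size $q^{1 + o(1)}$, so this estimate is as strong as the Lindel\"{o}f hypothesis on average. The conductor is the \emph{sixth} power of the size of the family, and an approximate functional equation followed by the large sieve loses a full power of $q$.

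When only one form varies, level-aspect subconvexity for Rankin--Selberg $L$-functions is due to Kowalski, Michel, and VanderKam \cite{KMV02}, Michel \cite{Mic04}, Harcos and Michel \cite{HM06}, and Michel and Venkatesh \cite{MV10}; see also \cite{AKKLLY24,HY26}. The work closest to ours is that of Hu, Michel, and Nelson \cite{HMN22}, who allow joint ramification and save a small power of the conductor. Their unconditional theorem assumes trivial central characters and, for triple products, that two of the three levels are coprime, so it covers neither of our families. Blomer, Jana, and Nelson \cite{BJN23} prove the Weyl bound for triple products in the spectral aspect with two of the forms fixed. We know of no earlier bound of Weyl strength for the Rankin--Selberg or triple product $L$-function of nondihedral cusp forms of prime level.

Our proof begins with the period integral method of Bernstein and Reznikov \cite{BR10} and of Michel and Venkatesh \cite{MV10}. The Watson--Ichino formula and Bessel's inequality bound the moment \eqref{eqn:triplemoment} by $q^{1 + \e}$ times the mean value of $y^4 |f(z) g(z)|^2$. The condition \eqref{eqn:characters} is what makes this factor the sixth root of the conductor. The task is then to show that the mean value of $y^4 |f(z)|^4$ is $O_{\e}(q^{\e})$. Expanding this spectrally only produces another moment of the same difficulty; indeed, Blomer \cite{Blo13} and Buttcane and Khan \cite{BK15} use such moments in order to study $L^4$-norms. Ki \cite{Ki23} and Fischer \cite{Fis26} bound $L^4$-norms directly in the spectral and depth aspects, but their arguments rest on a stationary phase analysis of Whittaker functions that is not available at prime level.

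We use arithmetic geometry instead. A newform of weight $2$ is a differential on the Jacobian of $X_1(q)$, and Hecke operators are endomorphisms of this Jacobian. It follows that the sum of the masses of $f$ and its dual is a limit of normalised curvature forms of arithmetically nonnegative line bundles. The arithmetic Hodge index theorem bounds the energy of such a measure by an intersection number. Because the cusps are torsion points of the Jacobian, this intersection number is controlled by a Rankin--Selberg integral in its region of absolute convergence.

The use of the Hodge index theorem to bound energies by heights is well established; see \cite{Bos99} and \cite[Section 3.4]{Cha11}, and compare the variation of metrics in \cite{SUZ97}. For the principal polarisation of a Jacobian, it underlies the inequalities of de Jong \cite{dJ18} and Wilms \cite{Wil19} for the invariant $\varphi$ of Zhang \cite{Zha10}. We apply it to the degenerate polarisation cut out by a single newform.

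\subsection{Limitations}

The hypothesis that $f$ and $g$ have weight $2$ is essential to our argument, since forms of other weights do not define classes on the Jacobian. We prove nothing when either of them has higher weight or is a Maa\ss{} form. There is no such restriction on $h$, which enters only through Bessel's inequality. The primitivity of $\chi_1 \chi_2$ excludes the case where $g$ is the dual of $f$, so our results say nothing about $L(\frac{1}{2},\ad f)$. Finally, we do not track the dependence on $T$, and the dependence on $\e$ is ineffective because of the lower bound that we use for $L(1,\ad f)$.

\section{A Period Inequality for Moments of \texorpdfstring{$L$}{L}-Functions}

We normalise all $L$-functions to have centre $\frac{1}{2}$ and omit their archimedean factors. A superscript $(q)$ indicates that the Euler factors at primes dividing $q$ are also omitted. We let $d\mu$ denote the \emph{probability} measure on $\Gamma_1(q) \backslash \Hb$ proportional to $y^{-2} \, dx \, dy$. Given a newform
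\[f(z) = \sum_{n = 1}^{\infty} \lambda_f(n) \sqrt{n} \, e(nz)\]
of weight $2$ and level $q$, with $\lambda_f(1) = 1$, we set
\begin{equation}
\label{eqn:Ndefeq}
F(z) \coloneqq \frac{y f(z)}{\left(\int y^2 |f|^2 \, d\mu\right)^{1/2}}, \qquad \cN(f) \coloneqq \int |F|^4 \, d\mu.
\end{equation}
The first step towards Theorems \ref{thm:triple} and \ref{thm:RS} is to bound the relevant moments in terms of this quantity.

\begin{proposition}
\label{prop:period}
With $f$ and $g$ as in Theorem \ref{thm:triple}, the values $L(\frac{1}{2},f \otimes g \otimes h)$ are nonnegative, and
\begin{align}
\label{eqn:cuspidal}
\sum_{h \in \cB_T(q,\chi_3)} L\left(\frac{1}{2},f \otimes g \otimes h\right) & \ll_{T,\e} q^{1 + \e} \sqrt{\cN(f) \cN(g)}, \\
\label{eqn:continuous}
\int_{-\infty}^{\infty} \left|L\left(\frac{1}{2} + it,f \otimes g\right)\right|^2 e^{-\pi|t|} \, dt & \ll_{\e} q^{1 + \e} \sqrt{\cN(f) \cN(g)}.
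\end{align}
\end{proposition}

We shall use the bounds
\begin{equation}
\label{eqn:adjoint}
q^{-\e} \ll_{\e} L^{(q)}(1,\ad f) \ll_{\e} q^{\e}, \qquad 0 < L^{(q)}(1,\ad h) \ll_{T,\e} q^{\e}
\end{equation}
from \cite{HL94,Li10}, as well as the fact that $\prod_{p \mid q} C \ll_{C,\e} q^{\e}$ for any constant $C \geq 1$.

\subsection{The Cuspidal Spectrum}

Let $\pi_1$, $\pi_2$, and $\pi_3$ be the unitary cuspidal automorphic representations of $\GL_2(\A_{\Q})$ associated to $f$, $g$, and $h$. The product of their central characters is trivial.

Suppose that $p^n \parallel q$ with $n \geq 1$. Both $\pi_{i,p}$ and its central character have conductor $p^n$. This forces $\pi_{i,p}$ to be the principal series representation induced from a pair of unitary characters $(\alpha_i,\beta_i)$ of $\Q_p^{\times}$, with $\alpha_i$ unramified and $\beta_i$ of conductor $p^n$. Among the eight characters that make up the Langlands parameter of the triple product, $\alpha_1 \alpha_2 \alpha_3$ and its inverse $\beta_1 \beta_2 \beta_3$ are unramified, while the other six have conductor $p^n$. Thus $L(s,f \otimes g \otimes h)$ has conductor $q^6$, and
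\begin{equation}
\label{eqn:Lp}
L_p\left(\frac{1}{2},f \otimes g \otimes h\right) = \left|1 - \frac{\alpha_1 \alpha_2 \alpha_3(p)}{\sqrt{p}}\right|^{-2} \asymp 1.
\end{equation}
Likewise, $L(s,f \otimes g)$ has conductor $q^3$, and its Euler factor at $p$ is $(1 - \lambda_f(p) \lambda_g(p) p^{-s})^{-1}$.

We give $\PGL_2(\Q) \backslash \PGL_2(\A_{\Q})$ its invariant probability measure, give $\PGL_2(\Z_p)$ volume $1$, and fix a Haar measure on $\PGL_2(\R)$. Let $\phi_i = \bigotimes_v \phi_{i,v} \in \pi_i$ be smooth unit vectors that are spherical at all primes not dividing $q$, and define
\[I_v \coloneqq \int_{\PGL_2(\Q_v)} \prod_{i = 1}^{3} \frac{\langle \pi_{i,v}(\gamma) \phi_{i,v},\phi_{i,v}\rangle}{\langle \phi_{i,v},\phi_{i,v}\rangle} \, d\gamma.\]
The Watson--Ichino formula (\cite{Wat02}, \cite[Theorem 1.1]{Ich08}), which extends from $K$-finite vectors to smooth vectors by continuity, states that
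\begin{equation}
\label{eqn:Ichino}
\left|\int \phi_1 \phi_2 \phi_3\right|^2 = c \frac{\zeta^{(q)}(2)^2 L^{(q)}\left(\frac{1}{2},f \otimes g \otimes h\right)}{L^{(q)}(1,\ad f) L^{(q)}(1,\ad g) L^{(q)}(1,\ad h)} I_{\infty} \prod_{p \mid q} I_p
\end{equation}
for an absolute constant $c > 0$. We take each $\phi_{i,p}$ to be the newvector.

\begin{lemma}
\label{lem:Ip}
If $p^n \parallel q$ with $n \geq 1$, then $I_p$ is positive and $I_p \asymp p^{-n}$, with absolute implied constants.
\end{lemma}

\begin{proof}
Write $a(y) \coloneqq \diag(y,1)$, and give $\GL_2(\Z_p)$ and $\Z_p^{\times}$ volume $1$. We realise the first two newvectors as Whittaker functions $W_1$ and $W_2$ with respect to an unramified additive character, and the third as a function $\Phi$ in the induced model. The invariant norms on these models are given by
\[\|W\|^2 = \int_{\Q_p^{\times}} |W(a(y))|^2 \, d^{\times}y, \qquad \|\Phi\|^2 = \int_{\GL_2(\Z_p)} |\Phi(\kappa)|^2 \, d\kappa.\]
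All three representations are tempered. By \cite[Lemma 3.4.2]{MV10} (see also \cite[Lemma 3.4]{NPS14}),
\[I_p = c_p \frac{|\ell|^2}{\|W_1\|^2 \|W_2\|^2 \|\Phi\|^2},\]
where the positive constant $c_p \asymp 1$ depends only on the normalisation of measures, and
\[\ell \coloneqq \int_{\GL_2(\Z_p)} \int_{\Q_p^{\times}} W_1(a(y)\kappa) W_2(a(-y)\kappa) \Phi(a(y)\kappa) \, \frac{d^{\times}y}{|y|} \, d\kappa.\]

Let $K_0 \subset \GL_2(\Z_p)$ consist of the matrices whose lower left entry is divisible by $p^n$. This subgroup has index $V \coloneqq p^n (1 + p^{-1})$. It acts on each newvector through the central character evaluated at the lower right entry, and so the integrand defining $\ell$ is right $K_0$-invariant. The restriction of $\Phi$ to $\GL_2(\Z_p)$ is supported on $K_0$, and after scaling we have that
\[W_i(a(y)) = \alpha_i(y) |y|^{1/2} 1_{\Z_p}(y), \qquad \Phi(a(y)) = \alpha_3(y) |y|^{1/2}.\]
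Consequently,
\[\ell = \frac{1}{V} \left(1 - \frac{\alpha_1 \alpha_2 \alpha_3(p)}{\sqrt{p}}\right)^{-1}, \qquad \|W_i\|^2 = \left(1 - \frac{1}{p}\right)^{-1}, \qquad \|\Phi\|^2 = \frac{1}{V},\]
whence $I_p \asymp V^{-1}$.
\end{proof}

At the archimedean place, we use only translates of lowest weight vectors for $\pi_1$ and $\pi_2$, as translation preserves $L^4$-norms. Let $D_k$ denote the holomorphic discrete series representation of $\SL_2(\R)$ of weight $k$, and let $v_k \in D_k$ be a lowest weight unit vector.

\begin{lemma}
\label{lem:Iinfty}
Let $h \in \cB_T(q,\chi_3)$ be either a Maa\ss{} form or a holomorphic form of weight at least $4$. There exist $\gamma_1,\gamma_2 \in \GL_2(\R)$, dependent only on the weight of $h$, and a choice of $\phi_{3,\infty}$, such that for $\phi_{1,\infty} = \gamma_1 v_2$ and $\phi_{2,\infty} = \gamma_2 v_2$, the integral $I_{\infty}$ is positive and $I_{\infty} \gg_T 1$.
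\end{lemma}

\begin{proof}
Let $\sigma \coloneqq \diag(-1,1)$. The discrete series representation of $\PGL_2(\R)$ of weight $k$ restricts to $\SL_2(\R)$ as $D_k \oplus \sigma D_k$. The diagonal matrix coefficient of a vector in either summand is supported on the identity component, and those of $v_k$ and $\sigma v_k$ are complex conjugates.

If $h$ is a Maa\ss{} form, we take $\gamma_1 = 1$ and $\gamma_2 = \sigma$, and let $\phi_{3,\infty}$ have weight $0$. For $\gamma \in \SL_2(\R)$ with $\gamma i = z$, we have that $|\langle \gamma v_2,v_2\rangle| = 4y/|z + i|^2$. Therefore $I_{\infty}$ is a fixed positive multiple of
\[\int_{\Hb} \frac{16 y^2}{|z + i|^4} y^{\frac{1}{2} + it_h} \, \frac{dx \, dy}{y^2} = 8\pi \int_{0}^{\infty} \frac{y^{\frac{1}{2} + it_h}}{(1 + y)^3} \, dy = 4\pi \Gamma\left(\frac{3}{2} + it_h\right) \Gamma\left(\frac{3}{2} - it_h\right).\]
This is $\gg_T 1$, as $t_h \in [-T,T] \cup i[-\frac{1}{2},\frac{1}{2}]$.

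If $h$ is holomorphic of weight $k \geq 4$, then $k$ is even, and we take $\phi_{3,\infty} = \sigma v_k$. By \cite{Rep78}, $D_2 \otimes D_2 \cong \bigoplus_{m \geq 0} D_{4 + 2m}$. Let $w_k \in D_2 \otimes D_2$ correspond to $v_k$. The Schur orthogonality relations show that $I_{\infty}$ is a positive multiple, dependent only on $k$, of $|\langle \gamma_1 v_2 \otimes \gamma_2 v_2,w_k\rangle|^2$ whenever $\gamma_1,\gamma_2 \in \SL_2(\R)$. The translates of $v_2$ span a dense subspace of $D_2$, so this is nonzero for some choice of $\gamma_1$ and $\gamma_2$.
\end{proof}

\begin{proof}[Proof of \eqref{eqn:cuspidal}]
Suppose first that $h$ is holomorphic of weight $2$. The local root number of the triple product is $+1$ at every prime, since the local components are principal series, and is $-1$ at infinity, since the weights $(2,2,2)$ are balanced \cite{Pra90,HK91}. Hence $L(\frac{1}{2},f \otimes g \otimes h) = 0$.

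Now fix one of the $O(T)$ remaining weights, and choose $\phi_1$ and $\phi_2$ as in Lemma \ref{lem:Iinfty}. These are right translates of the normalised ad\`{e}lic lifts of $f$ and $g$, so that $\|\phi_1\|_4^4 = \cN(f)$ and $\|\phi_2\|_4^4 = \cN(g)$. For each $h$ of this weight, write $\phi_h$ for the corresponding choice of $\phi_3$. From \eqref{eqn:adjoint}, \eqref{eqn:Lp}, \eqref{eqn:Ichino}, and Lemmata \ref{lem:Ip} and \ref{lem:Iinfty},
\[0 \leq L\left(\frac{1}{2},f \otimes g \otimes h\right) \ll_{T,\e} q^{1 + \e} \left|\int \phi_1 \phi_2 \phi_h\right|^2.\]
The functions $\ol{\phi_h}$ are orthonormal and have the same central character as $\phi_1 \phi_2$. The inequalities of Bessel and of Cauchy--Schwarz now give
\[\sum_h \left|\int \phi_1 \phi_2 \phi_h\right|^2 \leq \int |\phi_1|^2 |\phi_2|^2 \leq \sqrt{\cN(f) \cN(g)}.\qedhere\]
\end{proof}

\subsection{The Continuous Spectrum}

Here the period can be unfolded, and we work classically.

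\begin{proof}[Proof of \eqref{eqn:continuous}]
Let $\chi \coloneqq \chi_1 \chi_2$. The rapidly decaying function $P(z) \coloneqq y^2 f(z) g(-\ol{z})$ is automorphic of weight $0$ and character $\chi$ for $\Gamma_0(q)$, as is the Eisenstein series
\[E_{\chi}(z,s) \coloneqq \sum_{\gamma \in \Gamma_{\infty} \backslash \Gamma_0(q)} \ol{\chi}(\gamma) \Im(\gamma z)^s.\]
For $\Re(s) > 1$, unfolding yields
\begin{align*}
\int_{\Gamma_0(q) \backslash \Hb} P(z) \ol{E_{\chi}(z,\ol{s})} \, \frac{dx \, dy}{y^2} & = \frac{\Gamma(s + 1)}{(4\pi)^{s + 1}} \sum_{n = 1}^{\infty} \frac{\lambda_f(n) \lambda_g(n)}{n^s} \\
& = \frac{\Gamma(s + 1)}{(4\pi)^{s + 1}} \frac{L(s,f \otimes g)}{L(2s,\chi)},
\end{align*}
and the outer equality persists on the line $\Re(s) = \frac{1}{2}$. Bessel's inequality for the continuous spectrum attached to the cusp at infinity shows that
\[\int_{-\infty}^{\infty} \left|\Gamma\left(\frac{3}{2} + it\right) \frac{L\left(\frac{1}{2} + it,f \otimes g\right)}{L(1 + 2it,\chi)}\right|^2 \, dt \ll \int_{\Gamma_0(q) \backslash \Hb} |P(z)|^2 \, \frac{dx \, dy}{y^2}.\]
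The volume of $\Gamma_0(q) \backslash \Hb$ is $O_{\e}(q^{1 + \e})$, while $\int y^2 |f|^2 \, d\mu$ and $\int y^2 |g|^2 \, d\mu$ are $O_{\e}(q^{\e})$ by the Rankin--Selberg formula for the Petersson norm and \eqref{eqn:adjoint}. By the Cauchy--Schwarz inequality, the right-hand side is therefore $O_{\e}(q^{1 + \e} \sqrt{\cN(f) \cN(g)})$. On the left-hand side, we insert the bounds $|\Gamma(\frac{3}{2} + it)|^2 \gg (1 + |t|)^2 e^{-\pi|t|}$ and $L(1 + 2it,\chi) \ll \log(q(2 + |t|))$.
\end{proof}

\section{An Energy Inequality on the Modular Curve}

Let $X \coloneqq X_1(q)$, viewed as a smooth projective curve over $\Q$. For a real-valued function $u$ on $\Hb$, we write
\[\Delta u \coloneqq y^2 (u_{xx} + u_{yy}), \qquad |\nabla u|^2 \coloneqq y^2 (u_x^2 + u_y^2).\]
With $F$ as in \eqref{eqn:Ndefeq} and $j$ the modular invariant, we define
\begin{equation}
\label{eqn:rhodefeq}
\rho(z) \coloneqq \frac{|F(z)|^2 + |F(-\ol{z})|^2}{2}, \qquad \rho_0(z) \coloneqq \frac{y^2 |j'(z)|^2}{3(1 + |j(z)|^2)^2}.
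\end{equation}
Both $\rho \, d\mu$ and $\rho_0 \, d\mu$ are probability measures on $X(\C)$, the latter being proportional to the pullback by $j$ of the Fubini--Study form. The function $\rho_0$ is bounded and independent of $q$. The goal of this section is to compare these two measures.

\begin{proposition}
\label{prop:energy}
For every smooth function $u \colon X(\C) \to \R$,
\begin{equation}
\label{eqn:energy}
\left(\int u (\rho - \rho_0) \, d\mu\right)^2 \leq \frac{1}{6} \int |\nabla u|^2 \, d\mu \int \rho \log(1 + |j|^2) \, d\mu.
\end{equation}
\end{proposition}

\subsection{The Arithmetic Hodge Index Theorem}

Let $K$ be a number field, and let $\cY$ be a regular scheme, projective and flat over $\cO_K$, whose generic fibre is a geometrically connected curve. We write $\cY(\C)$ for the disjoint union of the Riemann surfaces arising from all embeddings of $K$ in $\C$. A hermitian line bundle $\ol{L}$ on $\cY$ is a line bundle with a smooth metric over $\cY(\C)$ that is invariant under complex conjugation; its curvature form is denoted by $c_1(\ol{L})$. The arithmetic intersection pairing is symmetric and bilinear, and for any nonzero rational section $s$ of $M$ it satisfies
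\begin{equation}
\label{eqn:intersection}
\ol{L} \cdot \ol{M} = \adeg\left(\ol{L}|_{\dv s}\right) - \int_{\cY(\C)} \log \|s\| \, c_1(\ol{L}).
\end{equation}
The Hodge index theorem of Faltings \cite{Fal84} and Hriljac \cite{Hri85}, in the form valid for arbitrary smooth metrics \cite{Mor96,Bos99}, states that
\begin{equation}
\label{eqn:Hodge}
\ol{L} \cdot \ol{L} \leq 0 \quad \text{if $L$ has degree $0$ on the generic fibre.}
\end{equation}

We call $\ol{L}$ \emph{nonnegative} if $c_1(\ol{L}) \geq 0$ and $L$ is generated by global sections whose norm is everywhere at most $1$. For a smooth function $u \colon \cY(\C) \to \R$, we let $\cD(u)$ denote its Dirichlet integral, which is the integral of $(u_x^2 + u_y^2) \, dx \, dy$ in local holomorphic coordinates.

\begin{lemma}
\label{lem:Hodge}
Let $\ol{L}$ and $\ol{M}$ be nonnegative, and suppose that the integers $a \coloneqq \int_{\cY(\C)} c_1(\ol{L})$ and $b \coloneqq \int_{\cY(\C)} c_1(\ol{M})$ are positive. For every smooth function $u \colon \cY(\C) \to \R$,
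\[\left(\int_{\cY(\C)} u \left(\frac{c_1(\ol{L})}{a} - \frac{c_1(\ol{M})}{b}\right)\right)^2 \leq \frac{\ol{L} \cdot \ol{M}}{\pi ab} \cD(u).\]
\end{lemma}

\begin{proof}
On each integral curve in $\cY$, one of the generating sections of $L$ does not vanish identically, so $\ol{L}$ has nonnegative arithmetic degree on this curve. Taking $s$ in \eqref{eqn:intersection} to be a nonzero generating section, we find that $\ol{L} \cdot \ol{L} \geq 0$. The same is true of $\ol{M}$. The hermitian $\Q$-line bundle $\ol{N} \coloneqq a^{-1} \ol{L} - b^{-1} \ol{M}$ has degree $0$ on the generic fibre and thereby satisfies
\begin{equation}
\label{eqn:NN}
-\ol{N} \cdot \ol{N} \leq \frac{2}{ab} \ol{L} \cdot \ol{M}.
\end{equation}

Averaging $u$ with its composite with complex conjugation does not change $\int u \, c_1(\ol{N})$ and does not increase $\cD(u)$, so we may assume that $u$ is invariant. Let $\ol{\cO}(u)$ be the trivial bundle with the metric $\|1\| = e^{-u}$, whose curvature form is $\frac{1}{2\pi} (u_{xx} + u_{yy}) \, dx \wedge dy$. Applying \eqref{eqn:Hodge} to multiples of $\ol{N} + \ol{\cO}(ru)$ and expanding by means of \eqref{eqn:intersection}, we obtain
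\[\ol{N} \cdot \ol{N} + 2r \int_{\cY(\C)} u \, c_1(\ol{N}) - \frac{r^2}{2\pi} \cD(u) \leq 0\]
for all $r \in \R$. It follows that $(\int u \, c_1(\ol{N}))^2 \leq -\frac{1}{2\pi} (\ol{N} \cdot \ol{N}) \cD(u)$, and \eqref{eqn:NN} completes the proof.
\end{proof}

\subsection{Line Bundles from the Jacobian}

Let $J$ be the Jacobian of $X$. We fix a very ample line bundle $\Theta$ on $J$, defined over $\Q$, whose class is a multiple of the canonical principal polarisation, together with a basis $s_0,\ldots,s_m$ of its global sections. We give $\Theta$ a conjugation-invariant metric whose curvature form $\omega$ is translation-invariant, scaled so that $\|s_i\| \leq 1$ on $J(\C)$ for every $i$.

In order to have a model that is smooth along all of the cusps, we pass to a cover. Let $K \coloneqq \Q(e^{2\pi i/q})$, and let $Y$ be the geometrically connected modular curve $X(q)$ over $K$. It has a finite map to $X_K$, along which we pull back functions and forms without comment. Let $\cY_0$ be the normalisation in $Y$ of the $j$-line $\Pb^1_{\cO_K}$. By \cite[Theorem 10.9.1]{KM85}, the locus $j = \infty$ in $\cY_0$ is supported on a disjoint union of sections over $\cO_K$, and it has an open neighbourhood $\cU$ that is smooth over $\cO_K$.

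\begin{lemma}
\label{lem:bundles}
There exists a constant $C(q)$ with the following property. Let $\psi \colon X \to J$ be a nonconstant morphism over $\Q$ that sends every cusp to $0$. Then there exist a regular projective model $\cY$ of $Y$ and nonnegative hermitian line bundles $\ol{L}$ and $\ol{M}$ on $\cY$ such that $c_1(\ol{L}) = \psi^{\ast} \omega$, the form $c_1(\ol{M})$ is the pullback by $j$ of the Fubini--Study form of mass $1$, and
\begin{equation}
\label{eqn:LM}
\ol{L} \cdot \ol{M} \leq \frac{1}{2} \int_{\cY(\C)} \log(1 + |j|^2) \, \psi^{\ast} \omega + C(q).
\end{equation}
\end{lemma}

The size of $C(q)$ will play no role. All that matters is that it is independent of $\psi$.

\begin{proof}
We first construct two integral models of $\Theta$, neither of which depends on $\psi$. Let $\cJ$ be the N\'{e}ron model of $J_K$ over $\cO_K$. As $\cJ$ is regular, $\Theta_K$ extends to a line bundle $\widetilde{\Theta}$ on $\cJ$. As $\cJ$ is quasi-projective \cite[Section 6.4, Theorem 1]{BLR90}, $\widetilde{\Theta}$ is a difference of two globally generated line bundles. Thus there are morphisms $\eta_i \colon \cJ \to \Pb^{m_i}_{\cO_K}$ for $i \in \{1,2\}$ with
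\[\widetilde{\Theta} \cong \eta_1^{\ast} \cO(1) \otimes \eta_2^{\ast} \cO(-1).\]
Let $\eta_0 \colon J_K \to \Pb^m_K$ be the embedding given by $s_0,\ldots,s_m$, and let $\cA$ be the Zariski closure of the image of $J_K$ under $(\eta_0,\eta_1,\eta_2)$ in $\Pb^m \times \Pb^{m_1} \times \Pb^{m_2}$ over $\cO_K$. The line bundles $\cT \coloneqq \cO(1,0,0)$ and $\cT' \coloneqq \cO(0,1,-1)$ on $\cA$ both extend $\Theta_K$, and we give both of them the metric of $\Theta$. Since they agree on the generic fibre, there is a positive integer $d$ such that $d \cT \subseteq \cT'$.

Now let $\psi$ be given. By resolving the singularities of the closure of its graph in $\cY_0 \times \cA$ \cite{Lip78}, we obtain a regular projective model $\cY$ of $Y$ with morphisms to $\cY_0$ and to $\cA$. Let $\ol{L}$ and $\ol{L'}$ be the pullbacks of $\cT$ and $\cT'$ to $\cY$, and let $\ol{M}$ be the pullback by $j$ of $\cO(1)$ with the Fubini--Study metric. By construction, $\ol{L}$ and $\ol{M}$ are nonnegative and have the required curvature forms.

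The inclusion $d \cT \subseteq \cT'$ shows that $\ol{L'} - \ol{L}$ is represented by a vertical divisor $Z - \dv d$ with $Z$ effective. The bundle $M$ has nonnegative degree on each component of $Z$, so that
\begin{equation}
\label{eqn:LL'}
\ol{L} \cdot \ol{M} \leq \ol{L'} \cdot \ol{M} + b \log d,
\end{equation}
where $b \coloneqq \int_{\cY(\C)} c_1(\ol{M})$ depends only on $q$. Let $s$ be the section of $M$ whose divisor is $j^{\ast}(\infty)$ and whose norm is $(1 + |j|^2)^{-1/2}$. By \eqref{eqn:intersection},
\begin{equation}
\label{eqn:L'M}
\ol{L'} \cdot \ol{M} = \adeg\left(\ol{L'}|_{\dv s}\right) + \frac{1}{2} \int_{\cY(\C)} \log(1 + |j|^2) \, \psi^{\ast} \omega.
\end{equation}

We claim that the first term on the right-hand side is independent of $\psi$. Since $\cU$ is smooth, the N\'{e}ron mapping property extends $\psi$ to a morphism $\cU \to \cJ$, and this sends each cuspidal section to the zero section. Let $\cU' \subseteq \cY$ be the preimage of $\cU$, which contains the support of $\dv s$. The two morphisms from $\cU'$ to $\Pb^{m_1} \times \Pb^{m_2}$, one through $\cA$ and one through $\cJ$, agree on the generic fibre and hence everywhere. Therefore $L'|_{\cU'}$ is the pullback of $\widetilde{\Theta}$ along $\cU' \to \cU \to \cJ$. Each vertical component of $\dv s$ is contracted to a closed point of $\cJ$ and contributes $0$. Each horizontal component is a section and contributes the arithmetic degree of $\widetilde{\Theta}$ along the zero section. The multiplicities of the horizontal components sum to the degree of $j$ on $Y$, which proves the claim. The bound \eqref{eqn:LM} now follows from \eqref{eqn:LL'} and \eqref{eqn:L'M}.
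\end{proof}

\subsection{Isolating a Newform}

Let $\T$ be the ring of endomorphisms of $J$ generated by the Hecke operators $T_n$ and the diamond operators $\langle n\rangle$ with $(n,q) = 1$. These are defined over $\Q$, and we normalise them so that they act on the space $S_2(\Gamma_1(q))$ of invariant differentials in the usual way. Let $f_1,\ldots,f_r$ be an orthonormal basis of this space. For $\tau \in \T \otimes \R$ acting nontrivially, we define the probability density
\[\rho_{\tau}(z) \coloneqq \frac{y^2 \sum_{i = 1}^{r} |(\tau f_i)(z)|^2}{\int y^2 \sum_{i = 1}^{r} |\tau f_i|^2 \, d\mu},\]
which does not depend on the choice of basis and is unchanged when $\tau$ is scaled.

\begin{lemma}
\label{lem:projector}
There exists $\tau \in \T \otimes \R$ such that $\rho_{\tau} = \rho$.
\end{lemma}

\begin{proof}
The ring $\T$ acts by commuting normal operators, so $S_2(\Gamma_1(q))$ is the orthogonal sum of the eigenspaces of finitely many characters $\theta \colon \T \to \C$. This set of characters is closed under complex conjugation, because the antilinear involution $f \mapsto f^{\ast}$ given by $f^{\ast}(z) \coloneqq \ol{f(-\ol{z})}$ commutes with $\T$. If $\theta_f$ is the character of the newform $f$, then the eigenspaces of $\theta_f$ and $\ol{\theta_f}$ are $\C f$ and $\C f^{\ast}$ by multiplicity one.

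By the linear independence of characters, some $\tau_0 \in \T \otimes \C$ satisfies $\theta(\tau_0) = 1$ for $\theta \in \{\theta_f,\ol{\theta_f}\}$ and $\theta(\tau_0) = 0$ for all other $\theta$. The real part $\tau \in \T \otimes \R$ of $\tau_0$ has the same property, and so it acts as the orthogonal projection onto $\C f + \C f^{\ast}$. As $f$ and $f^{\ast}$ have the same norm and are either equal or orthogonal, $\rho_{\tau} = \rho$.
\end{proof}

We now combine these three lemmata.

\begin{proof}[Proof of Proposition \ref{prop:energy}]
Let $\iota \colon X \to J$ be the Abel--Jacobi map based at a rational cusp. By the Manin--Drinfeld theorem \cite{Dri73}, there is a positive integer $n_0$ such that $n_0 \iota$ sends every cusp to $0$. Take $\tau \in \T$ nonzero and $n$ a positive multiple of $n_0$, and set $\psi \coloneqq n \tau \circ \iota$. The form $\omega$ is a positive multiple of $i \sum_{l} \omega_l \wedge \ol{\omega_l}$, where $\omega_l$ is the invariant differential on $J$ corresponding to $f_l$. Hence
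\[\psi^{\ast} \omega = n^2 c_{\tau} \rho_{\tau} \, d\mu\]
on $X(\C)$, where $c_{\tau} > 0$ is independent of $n$.

We apply Lemma \ref{lem:Hodge} to the bundles supplied by Lemma \ref{lem:bundles} and to the pullback of $u$. The probability measures $c_1(\ol{L})/a$ and $c_1(\ol{M})/b$ push forward to $\rho_{\tau} \, d\mu$ and $\rho_0 \, d\mu$ on $X(\C)$. The map $j \colon \cY(\C) \to \Pb^1(\C)$ has degree $b$, so $\cY(\C)$ has hyperbolic area $\pi b/3$, and
\[\cD(u) = \frac{\pi b}{3} \int |\nabla u|^2 \, d\mu.\]
The factor $b$ therefore cancels, and we arrive at
\[\left(\int u (\rho_{\tau} - \rho_0) \, d\mu\right)^2 \leq \left(\frac{1}{6} \int \rho_{\tau} \log(1 + |j|^2) \, d\mu + \frac{C(q)}{3a}\right) \int |\nabla u|^2 \, d\mu.\]
Since $a$ is a fixed positive multiple of $n^2$, the term involving $C(q)$ disappears as $n$ tends to infinity. This proves \eqref{eqn:energy} with $\rho_{\tau}$ in place of $\rho$ for all nonzero $\tau \in \T$, and hence for all nonzero $\tau \in \T \otimes \Q$. Both sides are continuous in $\tau$, so the inequality holds for every $\tau \in \T \otimes \R$ that acts nontrivially. It remains to choose $\tau$ as in Lemma \ref{lem:projector}.
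\end{proof}

\section{Bounds for the Period and for the \texorpdfstring{$L$}{L}-Functions}

\subsection{The Size of the Period}

In view of Proposition \ref{prop:period}, the estimate that we still require is the following.

\begin{proposition}
\label{prop:N}
For a cuspidal newform $f$ of weight $2$ and level $q$, we have that $\cN(f) \ll_{\e} q^{\e}$.
\end{proposition}

We deduce this from \eqref{eqn:energy} with $u = \rho$, after bounding each of the two integrals on its right-hand side.

\begin{lemma}
\label{lem:gradient}
We have that $\int |\nabla \rho|^2 \, d\mu \leq \int \rho^2 \, d\mu$.
\end{lemma}

\begin{proof}
The function $\rho$ is a positive multiple of $y^2 (|f|^2 + |f^{\ast}|^2)$. Since $\log(|f|^2 + |f^{\ast}|^2)$ is subharmonic and $\Delta \log y^2 = -2$, we have that $\Delta \log \rho \geq -2$ away from the isolated zeroes of $\rho$. In other words,
\[\rho \Delta \rho - |\nabla \rho|^2 \geq -2\rho^2,\]
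and this holds everywhere by continuity. As $\rho$ and its derivatives decay exponentially at the cusps, $\int \rho \Delta \rho \, d\mu = -\int |\nabla \rho|^2 \, d\mu$. Integrating the inequality above yields the result.
\end{proof}

\begin{lemma}
\label{lem:cusps}
We have that $\int \rho \log(1 + |j|^2) \, d\mu \ll_{\e} q^{\e}$.
\end{lemma}

\begin{proof}
Let $E(z,s)$ be the Eisenstein series for $\SL_2(\Z)$, and let $1 < s \leq 2$. On the standard fundamental domain, $\log(1 + |j(z)|^2) \ll y \ll E(z,s)$. As $|j(-\ol{z})| = |j(z)|$, it suffices to bound
\[R(s) \coloneqq \int |F(z)|^2 E(z,s) \, d\mu(z)\]
at $s = 1 + \e$. Unfolding ad\`{e}lically gives the Euler product
\[R(s) = c_f \frac{\Gamma(s + 1)}{(4\pi)^s} \frac{\zeta^{(q)}(s) L^{(q)}(s,\ad f)}{\zeta^{(q)}(2s)} \prod_{p \mid q} R_p(s),\]
where $c_f > 0$ is independent of $s$ and, with $W_p$ the local Whittaker newvector,
\[R_p(s) \coloneqq \int_{\GL_2(\Z_p)} \int_{\Q_p^{\times}} |W_p(a(y)\kappa)|^2 |y|^{s - 1} \, d^{\times}y \, d\kappa.\]

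The vector $W_p$ is fixed by the principal congruence subgroup of level $q$, which is normal in $\GL_2(\Z_p)$. Each of its translates by $\kappa$ is thus fixed by the upper triangular unipotent matrices with upper right entry in $q\Z_p$, so that $W_p(a(y)\kappa) = 0$ unless $|y|_p \leq |q|_p^{-1}$. As $R_p(1) = \|W_p\|^2$ is finite, it follows that $R_p(s) \to R_p(1)$ as $s \to 1^{+}$ and that
\[\prod_{p \mid q} R_p(1 + \e) \leq q^{\e} \prod_{p \mid q} R_p(1).\]
On the other hand, $(s - 1) R(s) \to 3/\pi$ as $s \to 1^{+}$, since $\int |F|^2 \, d\mu = 1$. Using this to eliminate $c_f$, we find that
\[R(1 + \e) \ll_{\e} q^{\e} \frac{L^{(q)}(1 + \e,\ad f)}{L^{(q)}(1,\ad f)} \prod_{p \mid q} \left(1 - \frac{1}{p}\right)^{-1}.\]
Deligne's bound gives $L^{(q)}(1 + \e,\ad f) \leq \zeta(1 + \e)^3$, and so \eqref{eqn:adjoint} shows that $R(1 + \e) \ll_{\e} q^{3\e}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:N}]
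We apply \eqref{eqn:energy} to the product of $\rho$ and a smooth cutoff function that vanishes near the cusps. The exponential decay of $\rho$ and $\nabla \rho$ allows us to remove the cutoff, so that \eqref{eqn:energy} holds with $u = \rho$. Writing $B \coloneqq \int \rho^2 \, d\mu$, we deduce from Lemmata \ref{lem:gradient} and \ref{lem:cusps} that
\[\left(B - \int \rho \rho_0 \, d\mu\right)^2 \ll_{\e} q^{\e} B.\]
Since $0 \leq \int \rho \rho_0 \, d\mu \leq \sup \rho_0 \ll 1$, we must have that $B \ll_{\e} q^{\e}$. Finally, $|F|^2 \leq 2\rho$ by \eqref{eqn:rhodefeq}, whence $\cN(f) \leq 4B$.
\end{proof}

\subsection{The Size of the \texorpdfstring{$L$}{L}-Functions}

\begin{proof}[Proof of Theorem \ref{thm:triple}]
Insert Proposition \ref{prop:N}, for both $f$ and $g$, into \eqref{eqn:cuspidal}. Nonnegativity is part of Proposition \ref{prop:period}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:RS}]
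Write $L(s) \coloneqq L(s,f \otimes g)$. Proposition \ref{prop:N} and \eqref{eqn:continuous} give
\begin{equation}
\label{eqn:meansquare}
\int_{-\infty}^{\infty} \left|L\left(\frac{1}{2} + iv\right)\right|^2 e^{-\pi|v|} \, dv \ll_{\e} q^{1 + \e},
\end{equation}
and we must convert this into a pointwise bound. As $\chi_1 \chi_2$ is nonprincipal, $L(s)$ is entire. It has polynomial growth in vertical strips, and $\Lambda(s) \coloneqq q^{3s/2} (2\pi)^{-2s} \Gamma(s) \Gamma(s + 1) L(s)$ satisfies $|\Lambda(s)| = |\Lambda(1 - \ol{s})|$ \cite{Jac72}.

Let $0 < \e < \frac{1}{4}$ and $s = \frac{1}{2} + \e + it$ with $t \in \R$. By the residue theorem,
\[L(s)^2 = \frac{1}{2\pi i} \left(\int_{\Re(w) = 2} - \int_{\Re(w) = \frac{1}{2}}\right) L(w)^2 e^{(w - s)^2} \, \frac{dw}{w - s}.\]
The first integral is $O(1)$. For the second, we use \eqref{eqn:meansquare} and the bound $e^{-(v - t)^2} \ll e^{\pi|t| - \pi|v|}$. Together with the functional equation, this shows that
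\begin{align*}
\left|L\left(\frac{1}{2} + \e + it\right)\right|^2 & \ll_{\e} q^{1 + \e} e^{\pi|t|}, \\
\left|L\left(\frac{1}{2} - \e + it\right)\right|^2 & \ll_{\e} q^{1 + 7\e} (1 + |t|)^{8\e} e^{\pi|t|}.
\end{align*}
The function $L(s)^2 e^{(s - 1/2)^2}$ is therefore $O_{\e}(q^{1 + 7\e})$ on both edges of the strip $|\Re(s) - \frac{1}{2}| \leq \e$, and it tends to $0$ at infinity within this strip. By the maximum modulus principle, $|L(\frac{1}{2} + it)|^2 \ll_{\e} q^{1 + 7\e} e^{t^2}$, which proves the theorem.
\end{proof}

\end{document}
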